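# Sharp stability bounds and semiclassics at all coupling strengths in self-generated fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the ground state energy $E(\beta,h,V)$ of non-interacting spin-$1/2$ fermions in a potential $V$, minimized over all magnetic fields with the field energy $\beta\int B^2$ included. Erdős, Fournais and Solovej found the leading term as $h\to0$ when $\kappa=\beta h\to\infty$. For small $\kappa$ they bounded $-h^3E$ between multiples of $\kappa^{-3+\varepsilon}$ and $\kappa^{-3}$. We remove the $\varepsilon$, and we determine the leading semiclassical term uniformly in $\kappa\in(0,\infty)$. The main step is the construction of a magnetic field of strength at most one, in a ball of radius $R$, with $cR^3$ almost exact zero modes.

## 1 Introduction

The sum of the negative eigenvalues of a one-particle Hamiltonian is the ground state energy of a free Fermi gas. For spin-$1/2$ particles in $\mathbb R^3$ with magnetic field $B=\nabla\times A$, the kinetic energy is the Pauli operator $T_h(A)=[\sigma\cdot(-ih\nabla+A)]^2$. If the particles generate the field themselves, one adds the field energy and minimizes:
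$$E(\beta,h,V)=\inf_{A\in H^1(\mathbb R^3;\mathbb R^3)}\Big[\operatorname{Tr}(T_h(A)-V)_-+\beta\int B^2\Big]. \tag{1.1}$$
Here $x_-=\min\{x,0\}$. As in [EFS1, Appendix A], the trace is the infimum of the quadratic form over finite-rank density matrices $0\le\gamma\le1$. We write $\kappa=\beta h$ and $V_+=\max\{V,0\}$.

Erdős, Fournais and Solovej [EFS1] deduced from the magnetic Lieb–Thirring inequality of [LLS] that, for all $h,\beta>0$,
$$h^3E(\beta,h,V)\ge-C\int V_+^{5/2}-C\kappa^{-3}\int V_+^4. \tag{1.2}$$
For $V\in C_0^1$ and $0<\varepsilon<1/3$ they proved
$$h^3E(\beta,h,V)\le-c\int V_+^{5/2}-c_\varepsilon\kappa^{-3+2\varepsilon}\int V_+^{4-\varepsilon}+o(1),\qquad h\to0. \tag{1.3}$$
They also showed, for $V\in L^{5/2}\cap L^4$, that $h^3E\to-\frac2{15\pi^2}\int V_+^{5/2}$ when $h\to0$ and $\kappa\to\infty$.

Two questions remained. The first is whether (1.3) holds with $\varepsilon=0$. The second is what the leading term is when $\kappa$ does not tend to infinity. We answer both.

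The first question concerns zero modes of $D_A=\sigma\cdot(-i\nabla+A)$. A zero mode of diameter $\ell$ gains the energy $V$ and costs a field energy of order $\beta h^2/\ell$. Packing modes of the best size densely would produce the last term of (1.2). However, neighbouring modes interact, and for small $\kappa$ this interaction exceeds the gain. In [EFS1] the modes are moved apart, which causes the loss in (1.3).

We keep the density fixed and cancel the interaction. This is possible because of a gap between two exponents. To distinguish $R^3$ solutions from each other, one needs Taylor polynomials of degree about $R^{3/2}$. A bounded magnetic field, on the other hand, can suppress tunnelling over a distance $R$ by a factor $e^{-cR^2}$. The tunnelling is therefore weak enough to be cancelled by very small, rapidly oscillating fields.

### 1.1 Related results

The weak field regime is the one relevant to large atoms. There the remainder in the Weyl formula has been estimated in [EFS2, Iv]. I know of no later improvement of (1.3), and of no asymptotic formula for bounded $\kappa$.

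Zero modes in three dimensions were discovered by Loss and Yau [LY]. The geometric construction of Erdős and Solovej [ES], on which (1.3) rests, gives a number of modes of the order of the magnetic flux; see also [El]. For a bounded field in a ball of radius $R$, the flux is $O(R^2)$.

Several ideas below come from elsewhere.

- Bourgain and Klein [BK] compared the dimension of local solution spaces with unique continuation rates in order to bound densities of states. We use this comparison in the opposite direction.
- Our Carleman estimate is proved by the method of Agmon and Nirenberg [AN]. Related bounds for Dirac operators are in [DFR].
- Quadratic and cubic terms are used in control theory to reach directions that the linearization misses [CC].
- Our packing is a variant of that of Lieb and Lebowitz [LL], and our first approximate zero mode is of Aharonov–Casher type [AC].

## 2 Results

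In the first two theorems, $V\in L^{5/2}(\mathbb R^3)\cap L^4(\mathbb R^3)$ and $V_+\not\equiv0$.

**Theorem 2.1 (Sharp stability bounds).** *There are universal constants $C>c>0$, and a number $h_V>0$, such that for all $0<h<h_V$ and all $\beta>0$*
$$c\Big(\int V_+^{5/2}+(\beta h)^{-3}\int V_+^4\Big)\le-h^3E(\beta,h,V)\le C\Big(\int V_+^{5/2}+(\beta h)^{-3}\int V_+^4\Big).$$

**Theorem 2.2 (Semiclassics for all fields).** *There is a universal convex, non-increasing function $p:(0,\infty)\to(0,\infty)$ such that, as $h\to0$,*
$$h^3E(\beta,h,V)=-(1+o(1))\int_{\{V>0\}}V(x)^{5/2}\,p\Big(\frac{\beta h}{\sqrt{V(x)}}\Big)\,dx$$
*uniformly in $\beta\in(0,\infty)$. It is given by the variational formula (4.1), and*
$$\lim_{\kappa\to\infty}p(\kappa)=\frac2{15\pi^2},\qquad\lim_{\kappa\to0}\kappa^3p(\kappa)=c_0\in(0,\infty).$$

The upper bound on $E$ in Theorem 2.1 and the positivity of $c_0$ rest on the following result.

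**Theorem 2.3 (Zero modes of positive density).** *There is $c>0$ with the following property. For every sufficiently large $R$ there are $A\in C_0^\infty(\{|x|<3R\};\mathbb R^3)$ with $|\nabla\times A|\le1$, and a subspace of $H_0^1(\{|x|<3R\};\mathbb C^2)$ of dimension at least $cR^3$, on which*
$$\|D_A\psi\|\le\exp(-R^{1.99})\|\psi\|.$$

*Remark 1.* If $h\to0$ and $\beta h\to0$, at any relative rate, then $\beta^3h^6E(\beta,h,V)\to-c_0\int V_+^4$.

*Remark 2.* The order $R^3$ in Theorem 2.3 is optimal, by the heat kernel bound in Section 3.2. The exponent $1.99$ cannot be replaced by a number larger than $2$, by (A.1).

*Remark 3.* We do not compute $p$ or $c_0$ in closed form. We treat only the Pauli operator, and do not address the conjecture of [EFS1, Remark 3] on the spinless case.

## 3 Zero modes: Proof of Theorem 2.3

We write $\mathcal B(x,r)$ for a ball, $\mathcal B_r=\mathcal B(0,r)$, $\|\cdot\|_U$ for the norm of $L^2(U)$, and $U^s$ for the $s$-neighbourhood of $U$. The constants $c,C$ are universal and may change from line to line.

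### 3.1 Point interactions

Let $G_0$ be convolution with $i\sigma\cdot x/(4\pi|x|^3)$, so that $D_0G_0=1$. Let $\mathcal H_m$ be the space of polynomial solutions of $D_0u=0$ of degree at most $m$. Let $\Pi_m$ be the orthogonal projection onto $\mathcal H_m$ in $L^2(\mathcal B_1)$.

The homogeneous solutions of degree $l$ carry the irreducible representation of $SU(2)$ of spin $l+\frac12$, and different degrees are orthogonal. Thus $\dim\mathcal H_m=(m+1)(m+2)$. If $D_0u=0$ in $\mathcal B_1$, then
$$\|(u-\Pi_mu)(r\,\cdot)\|_{\mathcal B_1}\le r^m\|u\|_{\mathcal B_1},\qquad0<r<1. \tag{3.1}$$
By Schur's lemma, an operator on $\mathcal H_m$ that commutes with rotations also commutes with the parity $u\mapsto u(-\,\cdot)$. Since $G_0$ commutes with rotations and anticommutes with parity, $\Pi_mG_0\Pi_m=0$.

For a small vector field $a$ supported in $\mathcal B_1$, define the self-adjoint operator
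$$\mathcal T(a)=\sigma\cdot a\,(1+G_0\,\sigma\cdot a)^{-1}\quad\text{on }L^2(\mathcal B_1).$$
The following result is proved in Appendix B.

**Proposition 3.1.** *There is $C_0$ such that, for all large $m$, every Hermitian operator $Q$ on $\mathcal H_m$ with $\|Q\|\le m^{-C_0m}$ equals $\Pi_m\mathcal T(a)\Pi_m$ for some $a\in C_0^\infty(\mathcal B_1;\mathbb R^3)$ with $\|a\|_{C^1}\le e^{-m}$.*

It allows us to replace a finite-rank interaction by a magnetic field.

**Lemma 3.2.** *Let $m$ be large, $j\le m$ and $e^{-m}\le r<1$. Let $W=\Pi_jW\Pi_j$ be Hermitian with $\|W\|\le r^{2j+2}m^{-C_0m}$. Then there are $a\in C_0^\infty(\mathcal B_r;\mathbb R^3)$ with $\|a\|_{C^1}\le r^{-2}e^{-m}$, and a linear map $H^1(\mathcal B_2)\ni\psi\mapsto\zeta\in H^1_0(\mathcal B_2)$, such that with $f=(D_0+W)\psi$*
$$\|\zeta\|\le Cr^{-1}e^{-m}(\|\psi\|+\|f\|),\qquad\|D_a(\psi+\zeta)\|\le C\|f\|+Cr^m\|\psi\|.$$

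*Proof.* Put $a=r^{-1}\tilde a(\cdot/r)$. Then $\langle v,\mathcal T(a)u\rangle=r^2\langle v(r\cdot),\mathcal T(\tilde a)u(r\cdot)\rangle$. By Proposition 3.1 we can choose $\tilde a$ so that $\Pi_m\mathcal T(a)\Pi_m=W$. By (3.1),
$$|\langle v,(W-\mathcal T(a))u\rangle|\le Cr^m\|u\|_{\mathcal B_1}\|v\|_{\mathcal B_1}\quad\text{if }D_0u=D_0v=0\text{ in }\mathcal B_1. \tag{3.2}$$
The function $u=\psi+G_0(W\psi-f)$ solves $D_0u=0$ in $\mathcal B_2$. Since $WG_0W=0$, we have $W\psi=Wu+WG_0f$.

Choose $\chi\in C_0^\infty(\mathcal B_2)$ equal to $1$ on $\mathcal B_{3/2}$, and set $\zeta=\chi G_0(W\psi-\mathcal T(a)u)$. The bound on $\zeta$ follows from $\|\mathcal T(a)\|\le Cr^{-1}e^{-m}$.

On $\mathcal B_{3/2}$ we have $\psi+\zeta=(1+G_0\sigma\cdot a)^{-1}u+G_0f$. Hence $D_a(\psi+\zeta)=f+\sigma\cdot a\,G_0f$ there. Outside $\mathcal B_{3/2}$,
$$D_a(\psi+\zeta)=f+[D_0,\chi]G_0\big((W-\mathcal T(a))u+WG_0f\big).$$
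For $|y|\ge3/2$, the columns of the kernel $G_0(\cdot-y)$ are bounded solutions of $D_0v=0$ in $\mathcal B_1$. So (3.2) finishes the proof. ∎

### 3.2 Improving approximate zero modes

Call $A$ *$s$-porous* if every ball of radius $10$ contains a ball of radius $s$ on which $B=0$. Let $\mathbb T=(\mathbb R/20R\mathbb Z)^3$, with $R$ large.

**Proposition 3.3.** *Let $A$ be smooth and $10/R$-porous on $\mathbb T$, with $|B|\le1$. Let $K\subset\mathbb T$ be a compact set, any two points of which are joined by a path in $K$ of length at most $20R$. Let $\mathcal V\subset H^1(\mathbb T)$ be a finite-dimensional space of spinors supported in $K$ with*
$$\|D_A\psi\|\le\delta\|\psi\|,\qquad\delta=\exp(-R^{1.99}).$$
*Then there are a smooth real vector field $a$ and a linear map $\mathcal V\ni\psi\mapsto\tilde\psi\in H^1(\mathbb T)$ such that*
$$\|a\|_{C^1}\le e^{-R},\qquad\|\tilde\psi-\psi\|\le\tfrac12\|\psi\|,\qquad\|D_{A+a}\tilde\psi\|\le e^{-R^2}\|\psi\|.$$
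*The field $a$ is supported in balls of radius $R^{-2}$, at least $100$ apart and within distance $R^{0.97}$ of $K$.*

We fix some notation for the proof. Put $q=R^{1/200}$, so that $\delta=\exp(-R^2q^{-2})$, and let
$$\rho=R^{-1},\quad d_0=Rq^{-33},\quad d=Rq^{-8},\quad j=\lceil R^2q^{-24}\rceil,\quad j_*=\lceil R^2q^{-15}\rceil,\quad\epsilon=\exp(-R^2q^{-11}).$$

Write $D=D_A$. Let $P$ be its spectral projection for $[-1,1]$, let $\mathcal E=\operatorname{Ran}P$, and let $G=D^{-1}(1-P)$. We have $D^2\ge(-i\nabla+A)^2-1$. The diamagnetic inequality therefore gives
$$\dim\mathcal E\le C\operatorname{Tr}e^{\Delta}\le CR^3.$$

Take a maximal $d_0/2$-separated subset of $\mathbb T$. Move each of its points $x$ by at most $10$ so that $B=0$ on $\mathcal B(x,3\rho)$. We call the resulting points *sites*. There are at most $Cq^{99}$ of them, and the balls $\mathcal B(x,d_0)$ cover $\mathbb T$.

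Near a site $x$ we have $A=\nabla\lambda$ for some function $\lambda$. Let $J_x$ be the orthogonal projection onto
$$\{1_{\mathcal B(x,\rho)}e^{-i\lambda}u(\cdot-x):u\in\mathcal H_j\}.$$
For $U\subset\mathbb T$, let $J(U)$ be the sum of $J_x$ over the sites in $U$.

Finally, fix $x_0\in K$. Choose one more point $x_*$, at distance at least $d_0/10$ from all sites, with $19d\le|x_*-x_0|\le21d$ and $B=0$ on $\mathcal B(x_*,3\rho)$. Define $J_*$ like $J_x$, with $j_*$ in place of $j$.

The next lemma is proved in Appendix A.

**Lemma 3.4.** *(a) For all measurable $U\subset\mathbb T$ and all $u\in H^1(\mathbb T)$,*
$$\|u\|_U\le e^{2j}\big(\|J(U^d)u\|+\|Du\|_{U^d}\big)+e^{-4R^2}\|u\|.$$
*(b) Let $x$ be a site and let $g\in\operatorname{Ran}J_x$ satisfy $Pg=0$. If $3d\le|z-x|\le40d$, then*
$$\|J(\mathcal B(z,2d))Gg\|\ge\epsilon^{1/2}\|g\|.$$
*If $3d\le|x_*-x|\le40d$, then also $\|J_*Gg\|\ge\epsilon^{1/2}\|g\|$.*

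*Proof of Proposition 3.3.* We first correct the modes by a non-local operator $Q$. We then imitate $Q$ by interactions at single sites, and replace these by magnetic fields. Put $J=J(K^{10d})$.

**Step 1: A non-local correction.** Let $f\in L^2$ be supported in $K$. By Lemma 3.4(a),
$$|\langle f,u\rangle|\le\sqrt3\,\|f\|\,\big\|(e^{2j}Ju,\ e^{2j}Du,\ e^{-4R^2}u)\big\|.$$
The Riesz representation theorem gives $f=Jg+Dw+k$. Here $g,w,k$ depend linearly on $f$, we have $w\in H^1$, and
$$\|g\|,\|w\|\le2e^{2j}\|f\|,\qquad\|k\|\le2e^{-4R^2}\|f\|.$$
Apply this to $f=D\psi$ for $\psi\in\mathcal V$, and set $\Psi\psi=\psi-w$ and $\Xi\psi=Jg$. As operators on $\mathcal V$,
$$D\Psi=\Xi+O(e^{-4R^2}),\qquad\|\Psi-1\|+\|\Xi\|\le4e^{2j}\delta.$$

Lemma 3.4(a) also gives $\|J\psi\|\ge\frac12e^{-2j}\|\psi\|$ on $\mathcal V$. Thus $\Phi=J\Psi$ has the left inverse $L=(\Phi^*\Phi)^{-1}\Phi^*$, with $\|L\|\le4e^{2j}$. The operator $M=\Phi^*\Xi=\Psi^*\Xi$ is Hermitian up to $O(e^{-4R^2})$. Define
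$$Q=\tfrac12L^*(M+M^*)L-\Xi L-L^*\Xi^*.$$
Then $Q=JQJ$ is Hermitian, and $Q\Psi=-\Xi+\frac12L^*(M-M^*)$. Hence
$$\|Q\|\le\delta^{3/4},\qquad\|(D+Q)\Psi\|\le e^{-3R^2}. \tag{3.3}$$

**Step 2: Reduction to $\mathcal E$.** For a bounded Hermitian $W$ with $\|W\|\le1/2$, define
$$G_W=(1+GW)^{-1}G,\qquad\Omega_W=(1+GW)^{-1}|_{\mathcal E},\qquad F(W)=D|_{\mathcal E}+PW\Omega_W.$$
The operator $F(W)$ is the Feshbach operator on $\mathcal E$. It is Hermitian, and
$$P\Omega_W=1,\qquad(D+W)\Omega_W=F(W),\qquad\Omega_W^*(D+W)=F(W)P. \tag{3.4}$$

Given a small Hermitian $T$, put $W'=W+T(1-G_WT)^{-1}$. Then $1+GW'=(1+GW)(1-G_WT)^{-1}$. Together with (3.4), this gives
$$\Omega_{W'}=\Omega_W-G_WT\Omega_W,\qquad F(W')=F(W)+\Omega_W^*T\Omega_W. \tag{3.5}$$
If $T=J_xTJ_x$, then $W'-W$ has the same form.

**Step 3: Transport to $x_*$.** We construct $W=\sum_xJ_xW_xJ_x$, summed over the sites in $K^{10d}$, with $\|W\|\le R\epsilon$ and
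$$F(W)=F(0),\qquad\|J_*\Omega_We\|\ge\delta^{1/8}\|Je\|\quad\text{for all }e\in\mathcal E. \tag{3.6}$$

Let $K_k$ be the set of points joined to $x_0$ by a path in $K$ of length at most $kd$. Then $K_n=K$ for $n=\lceil20q^8\rceil$. Put $J^{(k)}=J(K_k^{10d})$ for $0\le k\le n$, and $J^{(-1)}=J_*$. For every site $x\in K_k^{10d}$,
$$\|J^{(k-1)}Gg\|\ge\epsilon^{1/2}\|g\|\qquad\text{if }g\in\operatorname{Ran}J_x,\ Pg=0. \tag{3.7}$$
For $k=0$ this is the last statement of Lemma 3.4(b). For $k\ge1$, choose $z'\in K_{k-1}$ within $11d$ of $x$. Then apply Lemma 3.4(b) at a point $z$ with $|z-z'|=3d$ and $3d\le|z-x|\le14d$.

Starting from $W=0$, we carry out rounds $k=n,n-1,\dots,0$. In round $k$ we apply (3.5) once at each site of $K_k^{10d}$, in any order, with $\|T\|\le\epsilon$. There are at most $Cq^{107}$ steps in all. So $\|W\|\le R\epsilon$ and $G_W=G+O(R\epsilon)$ throughout.

Let $\Omega$ denote $\Omega_W$ at the start of round $k$, and let $\Omega_x$ denote it just before the step at $x$. Put $U_x=J_x\Omega_x\mathcal E$. Choose a subspace $Z_x\subset\operatorname{Ran}J_x$ with $\dim Z_x=\dim U_x$ such that:

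- $Z_x$ is orthogonal to $U_x$ and to $\mathcal E$;
- $J^{(k-1)}GZ_x$ is orthogonal to $J^{(k-1)}\Omega\mathcal E$, and to $J^{(k-1)}GZ_{x'}$ for all earlier sites $x'$ of this round.

These are at most $Cq^{99}R^3$ linear conditions. Since $\operatorname{rank}J_x\ge R^4q^{-48}=q^{152}R^3$, such a subspace exists.

Let $\Theta_x$ be a partial isometry from $U_x$ onto $Z_x$, and take $T=\epsilon(\Theta_x+\Theta_x^*)$. Then $T\Omega_x=\epsilon\Theta_x\Omega_x$ and $\Omega_x^*T\Omega_x=0$. So $F$ does not change.

Fix $e\in\mathcal E$ and put $\mu=\|J^{(k)}\Omega e\|$. By (3.5) and induction over the sites, $\|(\Omega_x-\Omega)e\|\le4R\epsilon\mu$. Hence, at the end of the round,
$$\Omega_We=\Omega e-\epsilon\sum_xG\Theta_x\Omega_xe+O(R^2\epsilon^2\mu).$$
After we apply $J^{(k-1)}$, the explicit terms on the right are mutually orthogonal. By (3.7),
$$\|J^{(k-1)}\Omega_We\|\ge\epsilon^{3/2}\Big(\sum_x\|J_x\Omega_xe\|^2\Big)^{1/2}-CR^2\epsilon^2\mu\ge\epsilon^2\mu.$$
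Since $\epsilon^{2n+2}\ge\exp(-CR^2q^{-3})\ge\delta^{1/8}$, we obtain (3.6).

**Step 4: Conclusion.** By (3.6) there is an operator $\Lambda=\Lambda J_*$ with $\Lambda\Omega_W=J|_{\mathcal E}$ and $\|\Lambda\|\le\delta^{-1/8}$. We also have
$$F(Q)-F(0)=PJQ'J|_{\mathcal E},\qquad Q'=Q(1+GQ)^{-1}.$$
Apply (3.5) once more, with $T=\Lambda^*Q'\Lambda$. This adds to $W$ a term $W_*=J_*W_*J_*$ of norm at most $4\delta^{1/2}$. The new $W$ satisfies $F(W)=F(Q)$.

Set $\psi'=\Omega_WP\Psi\psi$. By (3.4) and (3.3),
$$\|(D+W)\psi'\|=\|F(Q)P\Psi\psi\|=\|\Omega_Q^*(D+Q)\Psi\psi\|\le2e^{-3R^2}\|\psi\|.$$
Since $\|(1-P)\psi\|\le\delta\|\psi\|$, we also have $\|\psi'-\psi\|\le CR\epsilon\|\psi\|$.

Now apply Lemma 3.2 at each site used and at $x_*$, after a gauge transformation and a dilation by $\rho$. Take
$$m=\lceil3R^2q^{-12}\rceil,\qquad r=\exp(-q^{12}).$$
The hypotheses hold because $j\le j_*\le m$ and
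$$jq^{12}+m\log m=o(R^2q^{-11}),\qquad j_*q^{12}+m\log m=o(R^2q^{-2}).$$
The corrections have disjoint supports, and $r^m\le e^{-3R^2}$. Adding them to $\psi'$ gives $\tilde\psi$, and the sum of the rescaled fields is $a$. ∎

### 3.3 Induction on the scale

Let $(r,\varphi,x_3)$ be cylindrical coordinates. Let $\xi$ be the distance to the circle $\{r=2R,\ x_3=0\}$, and let $\mathcal O_R=\{\xi<R\}$. This is a solid torus contained in $\mathcal B_{3R}$.

A *configuration of size $R$* consists of:

- a $1/R$-porous vector potential $A\in C_0^\infty(\{\xi<R-20\})$ with $|B|\le1-1/R$;
- a subspace $\mathcal V\subset H_0^1(\mathcal O_R)$ on which $\|D_A\psi\|\le\exp(-R^{1.994})\|\psi\|$.

Let $\nu(R)$ be the largest possible value of $\dim\mathcal V/|\mathcal O_R|$. It suffices to show that $\nu(R)\ge c$ for large $R$.

Call a function of $\xi$ *terraced* if it is constant on each interval $[2k,2k+1]$, $k\in\mathbb Z$. Terraced profiles will make our fields $1/2$-porous.

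**One mode.** The spinor $\psi_0=r^{-1/2}(1,ie^{i\varphi})^T$ satisfies $\sigma\cdot e_\varphi\psi_0=\psi_0$ and $D_0\psi_0=\psi_0/(2r)$. Therefore, for any function $\phi(\xi)$,
$$D_A(e^{-\phi}\psi_0)=0\qquad\text{for }A=\nabla\phi\times e_\varphi-\tfrac12\nabla\varphi.$$
Choose $\phi(0)=0$ and $\xi\phi'(\xi)=f(\xi)\ge0$. Here $f$ is smooth, terraced, supported in $(R/8,7R/8)$, equal to $cR^2$ on $[R/4,3R/4]$, and satisfies $|f'|\le R/40$. The first term of $A$ then has a field of size $|f'|/\xi\le1/5$.

Multiply the second term of $A$ by a terraced cutoff that falls from $1$ to $0$ between $3R/4$ and $7R/8$. Cut off the spinor between $R/2$ and $3R/4$, where $\phi\ge cR^2\log2$. This gives a configuration with $\dim\mathcal V=1$. Thus $\nu(R)\ge1/|\mathcal O_R|$ for large $R$.

**Packing.** Put $w=R^{0.9975}$ and $K=\{\xi\le R-5w\}$. We claim that $K$ contains disjoint translates of tori $\mathcal O_{R_i}$, with $R^{0.998}\le R_i\le R^{0.999}$, of total volume at least $(1-R^{-\alpha})|\mathcal O_R|$. Here $\alpha>0$ is universal.

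Place a copy of $\mathcal O_{1/8}$ in the unit cube. Up to a null set, its complement is a union of disjoint dyadic cubes with sides $\ell_i\le1/2$, where $\sum\ell_i^3<1$ and $\sum\ell_i^{5/2}<\infty$. Hence $\sum\ell_i^{3-\alpha'}\le1$ for some $\alpha'>0$.

Repeat this construction in every cube whose side exceeds $s$. By induction, the uncovered volume of a cube of side $\ell$ is at most $s^{\alpha'}\ell^{3-\alpha'}$. Apply this, with $s=8R^{0.998}$, to the grid cubes of side $R^{0.999}$ contained in $K$. The claim follows.

**The barrier.** Put an optimal configuration $(A_i,\mathcal V_i)$ in each small torus. Let $N=\lceil Rw/10\rceil$. Choose a smooth terraced function $b(\xi)$ with $|b'|\le R/2$, equal to $N$ for $\xi\le R-3w$ and to $0$ for $\xi\ge R-2w$. Set
$$A=b(\xi)\nabla\varphi+\sum_iA_i,\qquad\mathcal V=e^{-iN\varphi}\bigoplus_i\mathcal V_i.$$
The first term of $A$ has a field of size at most $1/2$, supported in $R-3w\le\xi\le R-2w$. A ball of radius $10$ meets at most one of the constituent fields. Hence $A$ is $R^{-0.999}$-porous and $|B|\le1-R^{-0.999}$.

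Since $0.998\cdot1.994>1.99$, Proposition 3.3 applies. The resulting $A+a$ is $1/R$-porous, and its field is at most $1-1/R$. Moreover, $a=0$ for $\xi\ge R-4w$. It remains to cut off $\tilde\psi$.

On $\{R-4w<\xi<R\}$, the operator $D=D_{A+a}$ commutes with $\mathcal L=-i\partial_\varphi+\sigma_3/2$. Let $\Pi$ be the spectral projection of $\mathcal L$ for $|\mathcal L+N|<N/2$. Consider the layers
$$I_1=\{R-4w<\xi<R-3w\},\qquad I_2=\{R-2w<\xi<R-w\}.$$
For $v=(1-\Pi)v\in H_0^1(I_1)$,
$$\|Dv\|=\|\nabla(e^{iN\varphi}v)\|\ge\frac{N-1}{6R}\|v\|\ge\frac w{70}\|v\|.$$
The same lower bound holds for $v=\Pi v\in H_0^1(I_2)$. Indeed, $A=0$ on $I_2$, and $|\mathcal L|>N/2$ on $\operatorname{Ran}\Pi$.

Apply these bounds to $\chi e^\phi(1-\Pi)\tilde\psi$ and $\chi e^\phi\Pi\tilde\psi$, respectively. Here $\phi$ is $w/140$ times the distance to the boundary of the layer, and $\chi(\xi)$ cuts off within distance $1$ of that boundary. The term containing $\nabla\phi$ is absorbed, and $\|D\tilde\psi\|\le e^{-R^2}\|\psi\|$. We conclude that $(1-\Pi)\tilde\psi$ on the middle third of $I_1$, and $\Pi\tilde\psi$ on the middle third of $I_2$, have norm at most $e^{-cw^2}\|\psi\|$.

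For $k=1,2$, let $\chi_k(\xi)$ fall from $1$ to $0$ in the middle third of $I_k$. Set
$$\hat\psi=\chi_1(1-\Pi)\tilde\psi+\chi_2\Pi\tilde\psi\in H_0^1(\mathcal O_R).$$
Then $\hat\psi=\tilde\psi$ for $\xi\le R-4w$. Hence $\|\hat\psi\|\ge\frac12\|\psi\|$ and $\|D\hat\psi\|\le Ce^{-cw^2}\|\psi\|$. Since $w^2=R^{1.995}$, we have obtained a configuration of size $R$ without losing any dimension.

**Conclusion.** For some $R_0$ and all $R\ge R_0$ we have shown that
$$\nu(R)\ge(1-R^{-\alpha})\inf\{\nu(R'):R^{0.998}\le R'\le R^{0.999}\}.$$
Enlarge $R_0$ so that $(1-R^{-\alpha})(1+R^{-0.999\alpha})\ge1+R^{-\alpha}$ for $R\ge R_0$, and so that the one-mode construction works for $R\ge R_0^{0.998}$. Choose $c>0$ such that $\nu(R)\ge c(1+R^{-\alpha})$ on $[R_0^{0.998},R_0]$. By induction, this inequality holds for all larger $R$. This proves Theorem 2.3. ∎

## 4 Semiclassics for all fields: Proof of Theorems 2.1 and 2.2

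Rescaling lengths by $h$ gives
$$-E(\beta,h,V)=\sup_{A,\gamma}\Big[\operatorname{Tr}\big(V(h\,\cdot)-D_A^2\big)\gamma-\kappa\int B^2\Big].$$

A *cell of side $\ell$* consists of $A\in H^1(Q_\ell;\mathbb R^3)$, where $Q_\ell=(0,\ell)^3$, and a finite-rank operator $0\le\gamma\le1$ with range in $H_0^1(Q_\ell;\mathbb C^2)$. Its densities are
$$(n,t,b)=\ell^{-3}\Big(\operatorname{Tr}\gamma,\ \operatorname{Tr}D_A^2\gamma,\ \int_{Q_\ell}B^2\Big),$$
where the kinetic energy is understood as a quadratic form. Define
$$p_\ell(\kappa,v)=\sup_{\text{cells of side }\ell}(vn-t-\kappa b),\qquad p(\kappa,v)=\sup_\ell p_\ell(\kappa,v),\qquad p(\kappa)=p(\kappa,1). \tag{4.1}$$
These functions are non-negative, jointly convex, and non-increasing in $\kappa$. They vanish for $v\le0$.

Dilations map $(n,t,b)$ to $(s^3n,s^5t,s^4b)$. Therefore, for $v>0$,
$$p(\kappa,v)=v^{5/2}p(\kappa/\sqrt v),\qquad\kappa^3p(\kappa)=\sup_{\text{cells}}\,(n-\kappa^{-2}t-b). \tag{4.2}$$

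**Lemma 4.1.** *Given a cell of side $\ell$ and a cube of side $L\ge10\ell$, there is a pair $(A',\gamma')$ supported in that cube, with $A'\in H^1(\mathbb R^3)$, whose particle number, kinetic energy and field energy equal $L^3n$, $L^3t$ and $L^3b$ up to factors $1+O(\ell/L)$. The implied constants are universal.*

*Proof.* Reflect the cell repeatedly in its faces. For a reflection $\mathcal R$ with unit normal $e$, use the maps $A\mapsto\mathcal RA(\mathcal R\,\cdot)$ and $\psi\mapsto\sigma\cdot e\,\psi(\mathcal R\,\cdot)$. They preserve the three quantities.

The tangential components of $A$ agree across the faces. So we obtain a $2\ell$-periodic potential whose curl is the reflected field and lies in $L^2_{\rm loc}$. By Fourier series, it is gauge equivalent to a periodic, divergence-free potential $A''\in H^1_{\rm loc}$ with $\|A''\|\le C\ell\|B\|$ on each period.

Cut off $A''$ across the outermost layer of complete periods in the large cube. Each of these periods then has at most $C$ times its original field energy. Put the reflected and gauge-transformed copies of $\gamma$ in the remaining complete periods. ∎

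Lemma 4.1 and (1.2), with $L\to\infty$, give
$$0\le p_\ell(\kappa,v)\le p(\kappa,v)\le C(v_+^{5/2}+\kappa^{-3}v_+^4). \tag{4.3}$$
A convex function that is bounded on a ball is Lipschitz on smaller balls. Hence, for $|v|,|v'|\le M$ and $|\kappa'/\kappa-1|\le1/2$,
$$|p_\ell(\kappa',v')-p_\ell(\kappa,v)|\le C_M(1+\kappa^{-3})\big(|v'-v|+|\kappa'/\kappa-1|\big). \tag{4.4}$$
The same bound holds for $p$.

*Proof of Theorem 2.2.* We first show that
$$\lim_{h\to0}\ \sup_{\kappa>0}\ \frac1{1+\kappa^{-3}}\Big|h^3E(\kappa/h,h,V)+\int p(\kappa,V(x))\,dx\Big|=0. \tag{4.5}$$

Both $-h^3E$ and $\int p(\kappa,V)$ are non-negative convex functionals of $V\in L^{5/2}\cap L^4$. After division by $1+\kappa^{-3}$ they are bounded on bounded sets, uniformly in $h$ and $\kappa$, by (1.2) and (4.3). They are therefore uniformly Lipschitz on bounded sets. So we may assume that $V$ is continuous with compact support.

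**Localization.** For large $\ell$, choose $\chi\in C_0^\infty(Q_\ell)$ with $0\le\chi\le1$ and
$$\theta:=\ell^{-3}\int\chi^2\ge1-C\ell^{-1/2},\qquad\int|\nabla\chi|^2\le C\ell^2.$$
With $\chi_y=\chi(\cdot-y)$ we have
$$\int\|D_A\chi_y\psi\|^2dy=\theta\ell^3\|D_A\psi\|^2+\|\nabla\chi\|^2\|\psi\|^2.$$
Each pair $(A|_{y+Q_\ell},\chi_y\gamma\chi_y)$ is a translated cell. Thus, if $\gamma$ is supported in $U$ and $W$ is a bounded function,
$$\operatorname{Tr}(W-D_A^2)\gamma-\kappa\int B^2\le\theta^{-1}\int_{U^{2\ell}}p_\ell\Big(\theta\kappa,\ \sup_{y+Q_\ell}W+\frac C\ell\Big)dy. \tag{4.6}$$
Apply this with $W=v$ to the states of Lemma 4.1, and let $L\to\infty$. Together with (4.4), this gives
$$0\le p(\kappa,v)-p_\ell(\kappa,v)\le C_M\ell^{-1/2}(1+\kappa^{-3}),\qquad|v|\le M. \tag{4.7}$$

**Lower bound on $E$.** Let $\phi_1^2+\phi_2^2=1$ be a smooth partition of unity, where $\phi_1$ has compact support and equals $1$ on $\operatorname{supp}V$. Put $I=|\nabla\phi_1|^2+|\nabla\phi_2|^2$. The IMS formula gives
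$$T_h(A)-V+h^2I\ge\phi_1(T_h(A)-V)\phi_1.$$
By the Lipschitz property, replacing $V$ by $V-h^2I$ changes $h^3E$ by $o(1)(1+\kappa^{-3})$. So it suffices to consider states supported in $\operatorname{supp}\phi_1$.

After rescaling, apply (4.6) with $W=V(h\,\cdot)$, and use (4.4). We obtain
$$-h^3E\le\int p(\kappa,V)+(1+\kappa^{-3})\big(C_V\ell^{-1/2}+o(1)\big),$$
where $o(1)\to0$ as $h\to0$ for fixed $\ell$, uniformly in $\kappa$.

**Upper bound on $E$.** Divide the rescaled space into cubes of side $L=h^{-1/2}$. In each cube let $v$ be the minimum of $V(h\,\cdot)$. If $v>0$, choose a cell of side $\ell$ with
$$vn-t-\kappa b\ge\max\{0,\ p_\ell(\kappa,v)-1/\ell\}.$$
Then $n\le p(\kappa,v+1)$ and $t+\kappa b\le vn$. Hence $n+t+\kappa b\le C_V(1+\kappa^{-3})$.

Fill each such cube using Lemma 4.1, and add the resulting states and vector potentials. By (4.4) and (4.7),
$$-h^3E\ge\int p(\kappa,V)-(1+\kappa^{-3})\big(C_V\ell^{-1/2}+o(1)\big).$$
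Letting $h\to0$ and then $\ell\to\infty$ proves (4.5).

**The function $p$.** Comparing (4.5) with the weak field asymptotics of [EFS1], recalled in Section 1, shows that $p(\kappa)\to2/(15\pi^2)$ as $\kappa\to\infty$.

Theorem 2.3 provides cells of side $6R$ with $n\ge c$ and $b\le1$, and with $t\to0$ as $R\to\infty$. Dilating them gives
$$p(\kappa)\ge\sup_{s>0}(cs^3-\kappa s^4)=c'\kappa^{-3}.$$
By (4.2), $\kappa^3p(\kappa)$ is non-decreasing. It therefore has a limit $c_0\in[c',\infty)$ as $\kappa\to0$.

Together with (4.2) and (4.3), we have shown that
$$c(v^{5/2}+\kappa^{-3}v^4)\le p(\kappa,v)\le C(v^{5/2}+\kappa^{-3}v^4),\qquad v\ge0. \tag{4.8}$$
In particular $\int p(\kappa,V)\ge c_V(1+\kappa^{-3})$. So (4.5) is the asserted asymptotic formula. ∎

*Proof of Theorem 2.1.* Combine Theorem 2.2 with (4.8). ∎

## Appendix A. Unique continuation: Proof of Lemma 3.4

Suppose that $|B|\le1$. For every $\tau\in\mathbb R$ and every $u\in H^1$ with compact support in a ball punctured at its centre $0$,
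$$\big\||x|^\tau e^{|x|^2/2}u\big\|\le\big\||x|^\tau e^{|x|^2/2}D_Au\big\|. \tag{A.1}$$

To prove this, use the gauge $x\cdot A=0$ and the variable $t=\log|x|$. Then
$$i(\sigma\cdot x)D_A=\partial_t-H(t),\qquad H(t)=\sigma\cdot\big(x\times(-i\nabla+A)\big),$$
and $H(t)$ is symmetric on $L^2(S^2;\mathbb C^2)$. In this gauge $A+(x\cdot\nabla)A=B\times x$, so $\|H'(t)\|\le e^{2t}$. With $\phi=\tau t+e^{2t}/2$ and $v=e^\phi u$, integration by parts gives
$$\int\|v'-(H+\phi')v\|^2dt\ge\int\langle v,(H'+\phi'')v\rangle\,dt\ge\int e^{2t}\|v\|^2dt.$$
After a shift of $\tau$, this is (A.1).

Now let $R^{1/2}\le t\le d$, $\rho/2\le s\le t/2$ and $\tau>0$. Apply (A.1), centred at $y$ and with exponent $-\tau$. Use a cutoff that rises between the radii $s/2$ and $s$ and falls between $2t$ and $3t$. This gives
$$\|u\|_{\mathcal B(y,t)}\le e^{5t^2}\Big[(2t/s)^\tau\big(\|u\|_{\mathcal B(y,s)}+\|Du\|_{\mathcal B(y,3t)}\big)+2^{-\tau}\|u\|_{\mathcal B(y,3t)}\Big]. \tag{A.2}$$

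**Part (a).** Let $y$ be a site, and gauge $A$ away near $y$. Then $u-G_0(1_{\mathcal B(y,\rho)}Du)$ is annihilated by $D_0$ in $\mathcal B(y,\rho)$. By (3.1),
$$\|u\|_{\mathcal B(y,\rho/2)}\le\|J_yu\|+C\|Du\|_{\mathcal B(y,\rho)}+2^{-j}\|u\|_{\mathcal B(y,\rho)}.$$
Insert this in (A.2), with $s=\rho/2$ and $(2t/s)^\tau=2^{j/2}$. If $t^2\log^2R\le j$, we get
$$\|u\|_{\mathcal B(y,t)}\le e^j\big(\|J_yu\|+\|Du\|_{\mathcal B(y,3t)}\big)+e^{-cj/\log R}\|u\|_{\mathcal B(y,3t)}. \tag{A.3}$$
The same estimate holds at $x_*$, with $J_*$ and $j_*$.

Take $t=d_0$ and sum over the sites in $U^{d_0}$. With a smaller $c$,
$$\|u\|_U\le Re^j\big(\|J(U^{d_0})u\|+\|Du\|_{U^{4d_0}}\big)+e^{-cj/\log R}\|u\|_{U^{4d_0}}.$$
Iterate this $\lfloor d/(4d_0)\rfloor$ times. Since $jd/d_0\ge R^2q$, part (a) follows.

**Part (b).** Let $\|g\|=1$ and $u=Gg$. Then $Du=g$ and $\|u\|\le1$. The spinor $g$ is the restriction to $\mathcal B(x,\rho)$ of a solution $\tilde g$ of $D\tilde g=0$ on $\mathcal B(x,3\rho)$, with $\|\tilde g\|\le3^{j+2}$.

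Let $\chi$ cut off between the radii $2\rho$ and $3\rho$. Then
$$1=\langle\chi\tilde g,Du\rangle=\langle[D,\chi]\tilde g,u\rangle.$$
So $u$ has norm at least $e^{-2j}$ on $\{2\rho<|\cdot-x|<3\rho\}$.

Apply (A.1), centred at $x$, with $\tau=d^2$. Use a cutoff that rises between $\rho$ and $3\rho/2$ and falls between $d$ and $2d$. Since $j=o(d^2)$, the contribution of the inner cutoff is absorbed. We obtain
$$\|u\|_{\{d<|\cdot-x|<2d\}}\ge e^{-Cd^2\log R}.$$

Next use (A.2) with $t=2s=d/50$, at points $y$ with $|y-x|\ge d/2$, taking $\tau=CY$. It shows that, for $Y\ge d^2$,
$$\|u\|_{\mathcal B(y,t)}\ge e^{-Y}\quad\Longrightarrow\quad\|u\|_{\mathcal B(y,t/2)}\ge e^{-C'Y}.$$
A chain of boundedly many such balls gives
$$\|u\|_{\mathcal B(z,d/100)}\ge e^{-Cd^2\log R}\qquad\text{whenever }3d\le|z-x|\le40d.$$

Part (a), with $U=\mathcal B(z,d/100)$, now gives $\|J(\mathcal B(z,2d))u\|\ge e^{-Cd^2\log R}$. If $z=x_*$, then (A.3) with $t=d/100$ gives $\|J_*u\|\ge e^{-2j_*}$, because $j_*\ge d^2q$. Both lower bounds exceed $\epsilon^{1/2}$. ∎

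## Appendix B. Oscillating fields: Proof of Proposition 3.1

We identify a vector field $a$ with the matrix $\sigma\cdot a$. Then
$$\Pi_m\mathcal T(a)\Pi_m=t_1(a)-t_2(a)+t_3(a)+O(\|a\|_\infty^4),\qquad t_n(a)=\Pi_ma(G_0a)^{n-1}\Pi_m. \tag{B.1}$$

Let $\mathcal A$ be the real space of Hermitian operators on $\mathcal H_m$, with the Hilbert–Schmidt norm. Its dimension is $N\le Cm^4$.

Time reversal $u\mapsto i\sigma_2\bar u$ commutes with $D_0$ and $G_0$, and anticommutes with $a$. Split $\mathcal A=\mathcal A_2\oplus\mathcal A_3$ into the operators that commute, respectively anticommute, with time reversal. Then $t_n(a)\in\mathcal A_n$ for $n=2,3$. This is why we need both the quadratic and the cubic term.

We use the following elementary fact throughout. For polynomials of degree at most $Cm$ in a fixed number of variables, three norms agree up to factors $m^{Cm}$: the largest coefficient, and the $L^2$ and $L^\infty$ norms on any ball of radius at least $m^{-C}$ contained in $\mathcal B_{m^C}$. We call a quantity *negligible* if it is $O(m^{Cm}e^{-m^2})$.

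**Step 1: Waves.** A *wave* is a field $f(x)e^{ik\cdot x}$ with
$$m^6\le|k|\le10m^6,\qquad f\in C_0^\infty(\mathcal B_1;\mathbb C^3),\qquad\|\nabla^lf\|_\infty\le m^{5l}\quad(0\le l\le3m^2).$$
A fixed cutoff function of Gevrey class $2$, multiplied by a polynomial of degree at most $Cm$ with bounded coefficients, satisfies these bounds after multiplication by $m^{-Cm}$. Let $\mathcal F_2$ be the set of real parts of waves. Let $\mathcal F_3$ be the set of sums of three elements of $\mathcal F_2$.

Consider the differential operator
$$G_k=\sum_{l<m^2}\big(-(\sigma\cdot k)^{-1}D_0\big)^l(\sigma\cdot k)^{-1}.$$
It satisfies $(\sigma\cdot k+D_0)G_k=1-(-D_0(\sigma\cdot k)^{-1})^{m^2}$. Each derivative costs a factor $Cm^5$, while $|k|\ge m^6$. Hence, for a normalized $u\in\mathcal H_m$,
$$G_0(e^{ik\cdot x}fu)=e^{ik\cdot x}G_k(fu)+\text{a negligible error in }L^2(\mathcal B_1).$$

Insert this in $\langle v,aG_0bu\rangle$, and in $\langle v,aG_0bG_0cu\rangle=\langle G_0a^*v,bG_0cu\rangle$. For waves $a,b,c$, these expressions become integrals of local quantities, up to negligible errors. They are therefore negligible if two of the supports are disjoint.

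By $m^2$ integrations by parts, they are also negligible if the sum of the frequencies has length at least $m^6$. The same applies to $\langle v,au\rangle$. In particular, $t_1$ is negligible on $\mathcal F_3$, and $t_3$ is negligible on $\mathcal F_2$.

**Step 2: Non-degeneracy.** We claim that, for $n=2,3$ and $\gamma\in\mathcal A_n$ with $\|\gamma\|=1$,
$$\sup_{a\in\mathcal F_n}|\operatorname{Tr}\gamma\,t_n(a)|\ge m^{-Cm}. \tag{B.2}$$

Let $\gamma(y,x)$ be the polynomial kernel of $\gamma$, and put $\sigma_0=1$. For $1\le\mu\le3$ and $0\le\nu\le3$, define
$$S_{\mu\nu}(x,z)=\operatorname{Re}\operatorname{tr}\big[i\sigma_\mu(\sigma\cdot z)\sigma_\nu\,\gamma(x-z,x)\big].$$

If $\gamma\in\mathcal A_2$, its kernel takes values in the real span of $1,i\sigma_1,i\sigma_2,i\sigma_3$. For $z\ne0$, the matrices $i\sigma_\mu(\sigma\cdot z)\sigma_\nu$ with $\mu,\nu\ge1$ span the same space. By rotation invariance,
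$$\sum_{\mu,\nu\ge1}S_{\mu\nu}^2\ge c|z|^2|\gamma(x-z,x)|^2.$$

If $\gamma\in\mathcal A_3$, then $\gamma(x-z,x)=ig_0+\sigma\cdot g$ with real $g_0$ and $g$. We find
$$(S_{10},S_{20},S_{30})=-2(g_0z+z\times g).$$
The two terms on the right are orthogonal. The equation $\sigma\cdot\nabla_y\gamma(y,x)=0$ gives $\operatorname{div}_zg=0$. Therefore
$$\operatorname{curl}_z(z\times g)=-(2+z\cdot\nabla_z)g,$$
and this recovers the coefficients of $g$ from those of $z\times g$.

In both cases, some $S_{\mu\nu}$ has a coefficient of size at least $m^{-Cm}$. Here $\nu\ge1$ if $n=2$, and $\nu=0$ if $n=3$. For these indices and for $k\neq0$, let
$$s(x,k)=\int e^{-ik\cdot z}\frac{S_{\mu\nu}(x,z)}{2\pi|z|^3}\,dz,$$
understood as a distributional Fourier transform.

Let $Y$ be a homogeneous harmonic polynomial of degree $l$, and let $r\ge0$ be an integer with $r+l\ge1$. The Fourier transform of $|z|^{2r-3}Y(z)$ is, for $k\ne0$,
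$$i^{-l}\,2^{2r+l}\pi^{3/2}\,\frac{\Gamma(r+l)}{\Gamma(3/2-r)}\,\frac{Y(k)}{|k|^{2r+2l}}.$$
This is [SW, Chapter IV, Theorem 4.1], analytically continued in the exponent. The constant has modulus at least $1$. Expand each homogeneous part of $S_{\mu\nu}(x,\cdot)$ in spherical harmonics. It follows that $|k|^{2m+2}s(x,k)$ is a polynomial of degree at most $Cm$ with a coefficient of size at least $m^{-Cm}$.

*The case $n=2$.* Let $\chi_1$ be a fixed Gevrey cutoff equal to $1$ on $\mathcal B_{1/2}$. Let $\chi$ be a polynomial times a fixed non-negative Gevrey cutoff that is supported in $\mathcal B_{1/2}$ and equals $1$ on $\mathcal B_{1/4}$. Put
$$a=\chi\sigma_\mu e^{-ik\cdot x},\qquad b=\chi_1\sigma_\nu e^{ik\cdot x}.$$
On $\mathcal H_m$, the operator $G_k$ is the exact inverse of $\sigma\cdot k+D_0$. So it equals convolution with $e^{-ik\cdot z}G_0(z)$. Step 1 then gives, up to a negligible error,
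$$\operatorname{Tr}\gamma(aG_0b+bG_0a)=\int\chi(x)s(x,k)\,dx.$$
We can choose $k$ within distance $1$ of $2m^6e_1$ so that $\|s(\cdot,k)\|_{\mathcal B_{1/4}}\ge m^{-Cm}$. Take the polynomial in $\chi$ proportional to $\overline{s(\cdot,k)}$. Splitting $a$ and $b$ into real and imaginary parts and polarizing gives (B.2).

*The case $n=3$.* Keep the form of $a$, and take
$$b=\chi_1\sigma_1e^{i(k+\lambda e_3)\cdot x},\qquad c=\chi_1\sigma_2e^{-i\lambda x_3}.$$
Sum $\operatorname{Tr}\gamma\,aG_0bG_0c$ over the six orderings of $a,b,c$. By Step 1, the sum equals $\int\chi(x)s_3(x,k,\lambda)\,dx$ up to a negligible error. Here $s_3$ is obtained by omitting the cutoffs and replacing each $G_0$ by the appropriate $G_{k'}$, acting on polynomials. Consequently
$$\big(|k|^2\,|k+\lambda e_3|^2\,\lambda^2\big)^{m+1}s_3(x,k,\lambda)$$
is a polynomial of degree at most $Cm$.

To find one of its coefficients, let $\lambda\to\infty$ in this rational function. The two orderings with $a$ in the middle are $O(\lambda^{-2})$. In the other four, $b$ and $c$ combine to give, on polynomials,
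$$\sigma_1G_{-\lambda e_3}\sigma_2+\sigma_2G_{k+\lambda e_3}\sigma_1=\frac{-\sigma_1\sigma_3\sigma_2+\sigma_2\sigma_3\sigma_1}{\lambda}+O(\lambda^{-2})=\frac{2i}\lambda+O(\lambda^{-2}),$$
together with the corresponding adjoint expression. Thus $\lambda s_3\to2is$, where $s$ is formed with $\nu=0$.

The coefficient of $\lambda^{4m+3}$ in the polynomial above is therefore $2i|k|^{2m+2}s$. So we can choose $(k,\lambda)$ within distance $1$ of $(2m^6e_1,2m^6)$ with $\|s_3(\cdot,k,\lambda)\|_{\mathcal B_{1/4}}\ge m^{-Cm}$. Choosing $\chi$ as before and polarizing proves (B.2).

**Step 3: Signs.** We show that (B.2) holds without the absolute value. For $n=3$, replace $a$ by $-a$ if necessary.

For $n=2$, let $SU(2)\times\mathbb Z_2$ act on $\mathcal F_2$ by rotations and by $a\mapsto a(-\,\cdot)$. Let it act on $\mathcal A$ by conjugation, with an extra minus sign for the parity. The map $t_2$ is equivariant. By Section 3.1, $\mathcal A$ has no non-zero invariant vector. Hence the real function $f(g)=\operatorname{Tr}\gamma\,t_2(g\cdot a)$ has mean zero for the normalized Haar measure.

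The function $f$ belongs to a translation-invariant space of dimension at most $N^2$. Therefore
$$\|f\|_\infty^2\le N^2\|f\|_2^2\le N^2\|f\|_\infty\|f\|_1\le2N^2\|f\|_\infty\max f.$$
This proves the claim. By separation of convex sets, the convex hull of $t_n(\mathcal F_n)$ contains the ball of radius $m^{-Cm}$ about $0$ in $\mathcal A_n$.

**Step 4: Surjectivity.** Choose $2N(N+1)$ disjoint balls of radius at least $m^{-C}$ in $\mathcal B_1$. Transplant $\mathcal F_2$ and $\mathcal F_3$ to each of them by translation and dilation. These maps preserve $\mathcal H_m$, commute with time reversal, and distort norms by at most $m^{Cm}$. So the conclusions of Steps 1 and 3 hold for each ball. By Step 1, $t_2$ and $t_3$ are additive over different balls, up to negligible errors.

We use Bárány's theorem [Ba]: if a point of $\mathbb R^l$ lies in the convex hull of each of $l+1$ sets, then it is a convex combination of $l+1$ points, one from each set.

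Fix orthonormal bases $(e_i)$ of $\mathcal A_2$ and $(e_i')$ of $\mathcal A_3$, and let $\eta=m^{-Cm}$ with $C$ large. Assign a separate group of balls to each of the targets $\pm\eta e_i$ and $\eta e_i'$. Apply Bárány's theorem, and multiply the selected fields by the square roots, respectively the cube roots, of the convex weights. We obtain fields $b_i^\pm$ and $c_i$ with disjoint supports and $C^1$ norms at most $m^C$. Up to negligible errors they satisfy
$$t_2(b_i^\pm)=\pm\eta e_i,\qquad t_3(b_i^\pm)=0,\qquad t_3(c_i)=\eta e_i',$$
and $t_1$ is negligible on all of them.

Let $0<\tau<1$, and let $Z=Z_2+Z_3\in\mathcal A$ with $\|Z\|\le\tau^3$. Using real cube roots, define
$$c=\sum_i\big(\langle e_i',Z_3\rangle/\eta\big)^{1/3}c_i,\qquad y_i=-\langle e_i,Z_2+t_2(c)\rangle,\qquad a(Z)=c+\sum_i\big(|y_i|/\eta\big)^{1/2}b_i^{\operatorname{sgn}y_i}.$$
The field $a(Z)$ depends continuously on $Z$, and $\|a(Z)\|_{C^1}\le m^{Cm}\tau$. Take $\tau=m^{-C'm}$ with $C'$ large. Then $\|a(Z)\|_{C^1}\le e^{-m}$. By (B.1), for large $m$,
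$$\|\Pi_m\mathcal T(a(Z))\Pi_m-Z\|\le m^{Cm}(\tau^4+e^{-m^2})\le\tfrac12\tau^3.$$

If $\|Q\|\le\tau^3/2$, the continuous map $Z\mapsto Q+Z-\Pi_m\mathcal T(a(Z))\Pi_m$ sends the ball $\|Z\|\le\tau^3$ into itself. By Brouwer's theorem it has a fixed point $Z$, and then $\Pi_m\mathcal T(a(Z))\Pi_m=Q$. ∎

## References

[AC] Y. Aharonov, A. Casher, *Ground state of a spin-1/2 charged particle in a two-dimensional magnetic field.* Phys. Rev. A **19** (1979), 2461–2462.

[AN] S. Agmon, L. Nirenberg, *Lower bounds and uniqueness theorems for solutions of differential equations in a Hilbert space.* Comm. Pure Appl. Math. **20** (1967), 207–229.

[Ba] I. Bárány, *A generalization of Carathéodory's theorem.* Discrete Math. **40** (1982), 141–152.

[BK] J. Bourgain, A. Klein, *Bounds on the density of states for Schrödinger operators.* Invent. Math. **194** (2013), 41–72.

[CC] J.-M. Coron, E. Crépeau, *Exact boundary controllability of a nonlinear KdV equation with critical lengths.* J. Eur. Math. Soc. **6** (2004), 367–398.

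[DFR] U. Das, L. Fanelli, L. Roncal, *Quantitative Landis-type result for Dirac operators.* arXiv:2602.16049.

[El] D. M. Elton, *Asymptotics for Erdős–Solovej zero modes in strong fields.* arXiv:1505.06019.

[EFS1] L. Erdős, S. Fournais, J. P. Solovej, *Stability and semiclassics in self-generated fields.* arXiv:1105.0506.

[EFS2] L. Erdős, S. Fournais, J. P. Solovej, *Second order semiclassics with self-generated magnetic fields.* arXiv:1105.0512.

[ES] L. Erdős, J. P. Solovej, *The kernel of Dirac operators on $S^3$ and $\mathbb R^3$.* Rev. Math. Phys. **13** (2001), 1247–1280.

[Iv] V. Ivrii, *Local trace asymptotics in the self-generated magnetic field.* arXiv:1108.4188.

[LL] E. H. Lieb, J. L. Lebowitz, *The constitution of matter: existence of thermodynamics for systems composed of electrons and nuclei.* Adv. Math. **9** (1972), 316–398.

[LLS] E. H. Lieb, M. Loss, J. P. Solovej, *Stability of matter in magnetic fields.* Phys. Rev. Lett. **75** (1995), 985–989.

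[LY] M. Loss, H.-T. Yau, *Stability of Coulomb systems with magnetic fields III.* Commun. Math. Phys. **104** (1986), 283–290.

[SW] E. M. Stein, G. Weiss, *Introduction to Fourier Analysis on Euclidean Spaces.* Princeton University Press, 1971.
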